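# Affine–proper factorization and Nagata compactification for algebraic stacks with finite stabilizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Temkin proved that a separated morphism of quasi-compact quasi-separated schemes factors as an affine morphism followed by a proper one. We prove this for all quasi-compact algebraic stacks with quasi-finite and separated diagonal. In particular, every separated morphism of finite type between such stacks has a compactification. There is no assumption on the characteristic, and the stabilizers may be wild or non-reduced.

## 1. Introduction

### Previous results

Temkin's decomposition theorem [T, Thm. 1.1.3] says that a morphism of quasi-compact quasi-separated schemes is separated if and only if it is an affine morphism followed by a proper morphism. It strengthens Nagata's compactification theorem [N, C]. The best extensions I know of are the following.

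* For algebraic spaces, compactification is due to Conrad–Lieblich–Olsson [CLO]. Temkin–Tyomkin [TT] proved the decomposition theorem for algebraic spaces.
* Over a field of characteristic 0, Kresch [K] compactified separated Deligne–Mumford quotient stacks with quasi-projective coarse space.
* In the preprint [R4], Rydh compactified representable separated morphisms of finite type between stacks with quasi-finite separated diagonal. He also compactified *strictly tame* separated morphisms of finite type between Deligne–Mumford stacks. Strict tameness requires in particular that the relative stabilizers have order prime to the residue characteristic.

An approach to wild Deligne–Mumford stacks through Artin–Schreier stacks is proposed in the lecture [R5]. I know of no proof of a general compactification theorem for such stacks, or for stacks with non-reduced stabilizers.

### The new result

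Call an algebraic stack a **qf-stack** if it is quasi-compact and its diagonal is quasi-finite (in particular quasi-compact) and separated.

**Theorem 1.1.** *Let $f:\mathcal X\to\mathcal S$ be a morphism of qf-stacks.*

*(a) The morphism $f$ is separated if and only if it factors as $\mathcal X\xrightarrow{a}\mathcal Z\xrightarrow{p}\mathcal S$, where $a$ is affine and $p$ is proper with finite diagonal.*

*(b) If $f$ is separated and of finite type, then $a$ can moreover be chosen to be a schematically dense open immersion.*

*In both cases, if $f$ is representable then $p$ can be chosen representable.*

For example, every separated Deligne–Mumford stack of finite type over an arbitrary field, or over $\mathbb Z$, is open in a proper stack with finite diagonal. The same holds for every Artin stack of finite type with finite diagonal.

The theorem is new for morphisms that are neither representable nor strictly tame Deligne–Mumford. No quotient presentation or quasi-projectivity is assumed. For a quasi-compact separated morphism to a qf-stack, the hypothesis on $\mathcal X$ says only that its stabilizers are affine. It cannot be dropped (Example 8.1).

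In characteristic 0 the stack $\mathcal Z$ is automatically Deligne–Mumford. In other characteristics the construction may produce non-reduced stabilizers on the boundary. I do not claim that a wild Deligne–Mumford stack has a Deligne–Mumford compactification.

### Method

The proof combines three results.

1. A stack with finite diagonal becomes a quotient stack after blowing up outside a suitable open substack (§4).
2. Quotient stacks with quasi-projective coarse space map representably to certain stacks of homogeneous forms. These are smooth over $\mathbb Z$, and we compactify them directly (§5).
3. Temkin's relative Riemann–Zariski space provides a compactification of the coarse space on which (1) applies Nisnevich-locally (§6).

We then extend the stack across the boundary one stratum at a time.

Several techniques are borrowed. Étale dévissage and the method of §3 come from Raynaud–Gruson [RG] and Rydh [R1, R4]. Faithful representations are obtained from flat covers as in [EHKV]. Proposition 5.1 applies, on a frame bundle, the finite-group-quotient argument used for normal algebraic spaces in [E, CLO]. The stacks of forms are related to the branchvarieties of Alexeev–Knutson [AK], whose results we do not use.

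## 2. Conventions and quoted results

"Representable" means representable by algebraic spaces. A morphism is representable if and only if it is injective on the stabilizer group schemes of geometric points. A morphism of qf-stacks is separated if and only if its diagonal is finite. Products without a subscript are over $\mathbb Z$, and a subscript such as $\mathcal X_T$ denotes base change.

A vector bundle is **faithful** if the stabilizer group scheme of each geometric point acts faithfully on the fibre. This property is preserved by representable pull-back.

A **compactification** of $\mathcal X\to\mathcal S$ is a schematically dense open immersion over $\mathcal S$ into a stack $\overline{\mathcal X}$ that is proper with finite diagonal over $\mathcal S$. Density can always be arranged by taking the schematic closure. Since a proper dense open immersion is an isomorphism, we have:

**(D)** If $\mathcal V\subset\mathcal S$ is open and $\mathcal X_{\mathcal V}\to\mathcal V$ is proper, then $\overline{\mathcal X}_{\mathcal V}=\mathcal X_{\mathcal V}$.

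For an open substack $\mathcal U$, a blow-up is **$\mathcal U$-admissible** if its centre misses $\mathcal U$. If $\mathcal U$ is schematically dense, it remains so after such a blow-up. An **étale neighbourhood** of a closed subset is an étale morphism that is an isomorphism over that subset with its reduced structure.

We use the following published results.

**(Q1)** [N, C, CLO] A separated scheme (resp. algebraic space) of finite type over $\mathbb Z$ is open in a proper scheme (resp. algebraic space) over $\mathbb Z$.

**(Q2)** [KM, R2] A stack $\mathcal Y$ of finite type with finite diagonal over a noetherian algebraic space $B$ has a coarse space $Y$, separated and of finite type over $B$. The map $\mathcal Y\to Y$ is a proper quasi-finite homeomorphism, and its formation commutes with flat base change.

**(Q3)** A qf-stack admits a quasi-finite, flat, finitely presented surjection from an affine scheme [R1, Thm. 7.1]. It also admits a finite surjection from a scheme [R3, Thm. B].

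**(Q4)** A quasi-coherent sheaf on a noetherian stack is the filtered union of its coherent subsheaves [LMB, 15.4]. A representable, separated, quasi-finite morphism of noetherian stacks is an open immersion followed by a finite morphism [LMB, 16.5].

**(Q5)** [RG, 5.7.12] If $Y\to V$ is a proper morphism of noetherian algebraic spaces that is an isomorphism over an open $U\subset V$, then some $U$-admissible blow-up of $V$ factors through $Y$.

**(Q6)** [R1, Thms. B, C and §4] Let $\mathcal V\subset\mathcal S$ be open, let $\mathcal T\to\mathcal S$ be an étale neighbourhood of its complement, and put $\mathcal V'=\mathcal V\times_{\mathcal S}\mathcal T$. Suppose given algebraic stacks over $\mathcal V$ and over $\mathcal T$, with an isomorphism between their pull-backs to $\mathcal V'$. Then they are the pull-backs of an essentially unique algebraic stack over $\mathcal S$.

**(Q7)** [HR, Thm. 4.1, Prop. 3.3] A qf-stack $\mathcal S$ has a filtration by quasi-compact opens $\emptyset=\mathcal S_0\subset\dots\subset\mathcal S_m=\mathcal S$, together with finitely presented étale neighbourhoods $\mathcal T_i\to\mathcal S_i$ of $\mathcal S_i\setminus\mathcal S_{i-1}$, such that each $\mathcal T_i$ has finite diagonal.

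**(Q8)** [R3, Thms. C, D] A qf-stack is a cofiltered limit, with affine transition maps, of qf-stacks of finite type over $\mathbb Z$. A separated morphism $f$ of qf-stacks is an affine morphism followed by a finitely presented morphism with finite diagonal. The first can be taken to be a closed immersion if $f$ is of finite type, and the second to be representable if $f$ is.

We also use the standard limit results for finitely presented morphisms [R3, App. B], and one result of [T] that is recalled in §6.

A **finite chart** of a stack is a finite, flat, finitely presented surjection onto it from an affine scheme. The following facts are standard.

**Lemma 2.1.**

*(a) If $\mathcal Y$ has a finite chart, so does every stack affine over $\mathcal Y$. If a finite étale cover of $\mathcal Y$ has a finite chart, so does $\mathcal Y$.*

*(b) If $\mathcal Y$ is proper and quasi-finite with finite diagonal over a henselian local ring $A$, then $\mathcal Y$ has a finite chart.*

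*(c) Let $\mathcal Y$ be finitely presented over a ring $A_0$, and let $A=\varinjlim A_i$ be a filtered colimit of $A_0$-algebras. If $\mathcal Y_A$ has a finite chart, so does some $\mathcal Y_{A_i}$.*

*(d) On a noetherian stack with a finite chart, every coherent sheaf $N$ is a quotient of a vector bundle of constant rank.*

*Proof.* Part (a) is clear, and (c) follows from the standard limit results.

(b) Take a quasi-finite flat cover $W\to\mathcal Y$ as in (Q3). Since $A$ is henselian, $W=W_1\sqcup W_2$, where $W_1$ is finite over $A$ and $W_2$ has empty closed fibre. The map $W_1\to\mathcal Y$ is finite because the diagonal of $\mathcal Y$ is finite. Its image is open and contains the closed fibre, so by properness it is all of $\mathcal Y$.

(d) Let $q:Z\to\mathcal Y$ be the chart. The map $\mathcal O\to q_*\mathcal O_Z$ is locally split, so evaluation at $1$ is a surjection $\mathcal Hom(q_*\mathcal O_Z,N)\to N$. Its source is the direct image of a coherent sheaf on the affine scheme $Z$, hence a quotient of some $(q_*\mathcal O_Z)^{m}$. Add trivial summands on the connected components to make the rank constant. ∎

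## 3. Flattening through an étale morphism

Let $\mathcal U\subset\mathcal Y$ be an open substack of a noetherian stack, and let $M$ be coherent on $\mathcal Y$. For $g:\mathcal Y_1\to\mathcal Y$, the **strict transform** of $M$ is the quotient of $g^*M$ by the subsheaf of sections vanishing on $g^{-1}\mathcal U$. Strict transforms are compatible with composition.

**Lemma 3.1.** *Let $\mathcal U$ be a schematically dense open substack of a noetherian stack $\mathcal Y$. Let $e:\mathcal Y'\to\mathcal Y$ be representable, separated, étale and of finite type. Let $M$ be a coherent sheaf on $\mathcal Y'$ that is locally free of rank $n$ on $\mathcal U'=e^{-1}\mathcal U$.*

*Then there is a finite sequence of $\mathcal U$-admissible blow-ups $\mathcal Y_1\to\mathcal Y$ such that the strict transform of $M$ on $\mathcal Y'\times_{\mathcal Y}\mathcal Y_1$ is locally free of rank $n$.*

*Proof.* We first recall that wherever the Fitting ideal $J=\operatorname{Fit}_n(M)$ is invertible, the quotient $\overline M$ of $M$ by the sections vanishing on $\mathcal U'$ is locally free of rank $n$.

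Locally, choose a presentation of $M$ with $m$ generators and an $(m-n)$-minor $\delta$ generating $J$. Since $\delta$ divides all other $(m-n)$-minors, Cramer's rule expresses $m-n$ of the generators in terms of the other $n$, up to elements killed by $\delta$. These elements vanish on $\mathcal U'$, where $\delta$ is a unit. So there is a surjection $\mathcal O^n\to\overline M$. It is an isomorphism on the schematically dense open $\mathcal U'$, hence injective.

Let $\mathcal Y^{\ge d}$ be the locus where the geometric fibres of $e$ have at least $d$ points. It is open, and it is empty for large $d$. By descending induction on $d\ge1$, we arrange that $M$ is locally free of rank $n$ over $\mathcal Y^{\ge d}$. Suppose this holds over $\mathcal Y^{\ge d+1}$, and put
$$C=V(J)\cap e^{-1}(\mathcal Y^{\ge d}).$$
The image of $C$ misses both $\mathcal U$ and $\mathcal Y^{\ge d+1}$.

Consider a point whose fibre has exactly $d$ points. On a suitable smooth neighbourhood $Y$ of it,
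$$\mathcal Y'_Y=Y\sqcup\dots\sqcup Y\sqcup R,$$
with $d$ copies of $Y$. The remainder $R$ lies over $\mathcal Y^{\ge d+1}$, so it misses $C$. Thus $C_Y=\bigsqcup_{i=1}^d V(J_i)$, where $J_i$ is the restriction of $J$ to the $i$-th copy.

It follows that $C\to\mathcal Y^{\ge d}$ is finite, and that the ideal $K=\operatorname{Fit}_0(e_*\mathcal O_C)$ on $\mathcal Y^{\ge d}$ restricts to $J_1\cdots J_d$ on $Y$. Blow up the schematic closure of $V(K)$ in $\mathcal Y$. This blow-up is $\mathcal U$-admissible. It makes $J_1\cdots J_d$ invertible, and therefore makes each $J_i$ invertible.

Fitting ideals commute with pull-back. So by the first part of the proof, the strict transform of $M$ is locally free of rank $n$ over $\mathcal Y^{\ge d}$. Replace $\mathcal Y$ by the blow-up and $M$ by its strict transform, and continue. The case $d=1$ proves the lemma. ∎

If $M$ is an ideal that is trivial on $\mathcal U'$, its strict transform is its inverse image ideal. Taking $n=1$ gives:

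**Corollary 3.2.** *With $\mathcal Y,\mathcal U,e$ as above, let $\mathcal B\to\mathcal Y'$ be a $\mathcal U'$-admissible blow-up. There is a finite sequence of $\mathcal U$-admissible blow-ups $\mathcal Y_1\to\mathcal Y$ such that $\mathcal Y'\times_{\mathcal Y}\mathcal Y_1\to\mathcal Y'$ factors through $\mathcal B$.* ∎

## 4. Producing faithful vector bundles

**Proposition 4.1.** *Let $\mathcal Y$ be a noetherian stack with finite diagonal. Let $j:\mathcal U\to\mathcal Y$ be an affine open immersion, and suppose $\mathcal U$ has a finite chart. Then there is a coherent sheaf $M$ on $\mathcal Y$, locally free of constant rank on $\mathcal U$, with the following property.*

*Let $g:\mathcal Y_1\to\mathcal Y$ be representable and of finite type, with $g^{-1}\mathcal U$ schematically dense. If the strict transform $L$ of $M$ on $\mathcal Y_1$ is locally free, then $L$ is faithful.*

*Proof.* Choose a quasi-finite flat surjection $w:W\to\mathcal Y$ with $W$ affine (Q3). The morphism $w$ is affine. Hence $\mathcal A=w_*\mathcal O_W$ is a flat quasi-coherent sheaf whose formation commutes with base change.

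Let $y$ be a geometric point of $\mathcal Y$. The fibre $W_y$ is a non-empty finite scheme. Its points are pairs consisting of a point $u$ of $W$ and an isomorphism $w(u)\simeq y$. The group scheme $\operatorname{Aut}(y)$ acts freely on these pairs. It therefore acts faithfully on the fibre $\mathcal A(y)=\Gamma(W_y,\mathcal O)$.

By (Q4), $W$ is open in a stack $\overline W$ that is finite over $\mathcal Y$. Let $N$ be the direct image of $\mathcal O_{\overline W}$, a coherent sheaf on $\mathcal Y$. The restriction map $N\to\mathcal A$ is surjective on every geometric fibre, because $W_y$ is open and closed in the finite scheme $\overline W_y$.

By Lemma 2.1(d) there is a surjection $E\to j^*N$ with $E$ a vector bundle of constant rank on $\mathcal U$. Put
$$Q=j_*E\times_{j_*j^*N}N .$$
Then $j^*Q=E$, and $Q\to N$ is surjective because $j_*$ is exact. By (Q4) there is a coherent subsheaf $M\subset Q$ with $j^*M=E$ that still surjects onto $N$. The composite $M\to\mathcal A$ is surjective on every geometric fibre.

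Now let $g$ be as in the statement. Since $g^*\mathcal A$ is flat and $g^{-1}\mathcal U$ is schematically dense, no non-zero local section of $g^*\mathcal A$ vanishes on $g^{-1}\mathcal U$. Hence $g^*M\to g^*\mathcal A$ factors through $L$.

For each geometric point $y_1$ of $\mathcal Y_1$ we obtain an $\operatorname{Aut}(y_1)$-equivariant surjection $L(y_1)\to\mathcal A(g(y_1))$. As $g$ is representable, $\operatorname{Aut}(y_1)$ is a subgroup scheme of $\operatorname{Aut}(g(y_1))$. So it acts faithfully on the target, and therefore on $L(y_1)$. ∎

## 5. Compactifying quotient stacks

Fix positive integers $n,k,r$. Let $\mathcal H=\mathcal H_{n,k,r}$ be the stack over $\mathbb Z$ that classifies a vector bundle $E$ of rank $n$ together with sections $f_1,\dots,f_r$ of $\operatorname{Sym}^kE$ having no common zero on $\mathbb P(E)=\operatorname{Proj}\operatorname{Sym}E$.

Thus $\mathcal H=[H/G]$, where $G=\mathrm{GL}_n$ and $H$ is the scheme of $r$-tuples of degree $k$ forms in $n$ variables with no common projective zero. The scheme $H$ is open in an affine space over $\mathbb Z$.

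**Proposition 5.1.** *The stack $\mathcal H$ has a compactification over $\mathbb Z$.*

*Proof.* We may assume $H\ne\emptyset$. Then $H$ is integral and normal, and its function field has characteristic 0.

*Step 1: $\mathcal H$ has finite diagonal.* The action map $G\times H\to H\times H$ is affine and of finite type, so it suffices to check the valuative criterion of properness. Let $R$ be a discrete valuation ring with fraction field $K$. Let $f,f'\in H(R)$ and $g\in G(K)$ satisfy $f'_i(v)=f_i(gv)$ for all $i$.

Write $\|\cdot\|$ for the maximum norm on $K^n$. For every $v\in K^n$,
$$\max_i|f_i(v)|=\|v\|^k .$$
Indeed, by homogeneity we may assume $\|v\|=1$, and then the reduction of $v$ is not a common zero of the reductions of the $f_i$. The same identity holds for $f'$. Hence $\|gv\|=\|v\|$ for all $v$, so $g\in G(R)$.

*Step 2: $H$ is a finite quotient of a $G$-torsor over a scheme.* By (Q3) there is a finite surjection $Z_0\to\mathcal H$ from a scheme. Passing to an irreducible component, we may take $Z_0$ integral. Then $P_0=Z_0\times_{\mathcal H}H$ is a $G$-torsor over $Z_0$, so it is integral. Since the function field of $H$ has characteristic 0, $P_0\to H$ is finite étale, of some degree $d$, over a dense $G$-invariant open $H^\circ$.

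Let $\Gamma$ be the symmetric group on $d$ letters. Inside the $d$-fold fibre power of $P_0$ over $H$, the tuples of pairwise distinct points over $H^\circ$ form a $\Gamma$-torsor over $H^\circ$. Let $P$ be its schematic closure. It carries commuting actions of $G$ and $\Gamma$.

The finite morphism $P/\Gamma\to H$ is an isomorphism over $H^\circ$, and the preimage of $H^\circ$ is schematically dense. Since $H$ is normal,
$$P/\Gamma=H .$$
The stack $Z=[P/G]$ is finite over $Z_0$, so it is a scheme. It is finite over $\mathcal H$, so by Step 1 it is separated and of finite type over $\mathbb Z$. The map $P\to Z$ is the frame bundle of a $\Gamma$-equivariant vector bundle $F$ of rank $n$.

*Step 3: extending the torsor.* Choose a proper scheme $Z_1$ containing $Z$ as an open subscheme (Q1). Let $\overline Z$ be the schematic closure of the immersion
$$Z\to\prod_{\gamma\in\Gamma}Z_1,\qquad z\mapsto(\gamma z)_\gamma .$$
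It is a $\Gamma$-equivariant compactification of $Z$.

Extend $F$ to a coherent sheaf on $[\overline Z/\Gamma]$ by (Q4), and apply Lemma 3.1 with $e$ the identity. After equivariant $Z$-admissible blow-ups of $\overline Z$, the bundle $F$ extends to a $\Gamma$-equivariant vector bundle. Its frame bundle $\overline P\to\overline Z$ carries commuting actions of $G$ and $\Gamma$, and contains $P$ as an invariant open subscheme.

*Step 4: taking the quotient.* Let $\overline H$ be the coarse space of $[\overline P/\Gamma]$. By (Q2), it is a separated algebraic space of finite type over $\mathbb Z$, the map $\overline P\to\overline H$ is finite and surjective, and $H=P/\Gamma$ is open in $\overline H$. Coarse spaces commute with flat base change, so the action of $G$ descends to $\overline H$ and extends the action on $H$.

The stack $\overline{\mathcal H}=[\overline H/G]$ is of finite type, has affine diagonal, and contains $\mathcal H$ as an open substack. There is a finite surjection
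$$q:\overline Z=[\overline P/G]\longrightarrow\overline{\mathcal H}.$$
Since $\overline Z$ is proper, $\overline{\mathcal H}$ is universally closed over $\mathbb Z$.

The composite $\Delta_{\overline{\mathcal H}}\circ q=(q\times q)\circ\Delta_{\overline Z}$ is finite and $q$ is surjective. Hence $\Delta_{\overline{\mathcal H}}$ is universally closed. Being affine and of finite type, it is finite. So $\overline{\mathcal H}$ is proper with finite diagonal. ∎

**Proposition 5.2.** *Let $T$ be a noetherian affine scheme and $Y$ a quasi-projective $T$-scheme. Let $\pi:\mathcal Y\to Y$ be proper and quasi-finite with finite diagonal. If $\mathcal Y$ has a faithful vector bundle $E$, then $\mathcal Y\to T$ has a compactification.*

*Proof.* We may assume that $E$ has constant rank $n\ge1$. By Lemma 2.1(b),(c), there is an étale surjection $Y'\to Y$, with $Y'$ affine, such that $\mathcal Y'=\mathcal Y_{Y'}$ has a finite chart $q:Z\to\mathcal Y'$. By repeating the chart over connected components, we may assume it has constant degree $d$.

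Write $E'$ for the pull-back of $E$ to $\mathcal Y'$, and choose global generators $s_1,\dots,s_l$ of $q^*E'$. Multiplication by $s_a$ is an endomorphism of $q_*\mathcal O_Z\otimes\operatorname{Sym}E'$, which is locally free of rank $d$ over $\operatorname{Sym}E'$. Its characteristic polynomial has the form
$$X^d+\sum_{i=1}^d c_{a,i}X^{d-i},\qquad c_{a,i}\in\Gamma(\mathcal Y',\operatorname{Sym}^iE').$$

Suppose all the $c_{a,i}$ vanish at a geometric point $v$ of $\operatorname{Spec}\operatorname{Sym}E'$. By the Cayley–Hamilton theorem, all the $s_a$ vanish at any lift of $v$ to $\operatorname{Spec}\operatorname{Sym}q^*E'$. So $v$ lies on the zero section. Therefore, with $k=d!$, the sections $c_{a,i}^{k/i}$ of $\operatorname{Sym}^kE'$ have no common zero on $\mathbb P(E')$.

By flat base change, there is thus a coherent subsheaf $F\subset\pi_*\operatorname{Sym}^kE$ whose local sections have no common zero on $\mathbb P(E)$. Let $\mathcal O(1)$ be ample on $Y$. Choose $m$ such that $F(km)$ is generated by global sections $f_1,\dots,f_r$.

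These are sections of $\operatorname{Sym}^k(E\otimes\pi^*\mathcal O(m))$ with no common projective zero. They define a morphism $h:\mathcal Y\to\mathcal H_{n,k,r}$. It is representable because $E\otimes\pi^*\mathcal O(m)$ is faithful.

Let $\overline Y$ be a projective closure of $Y$ over $T$, and let $\overline{\mathcal H}$ be as in Proposition 5.1. The representable morphism $(\pi,h):\mathcal Y\to\overline Y\times\overline{\mathcal H}$ factors as
$$\mathcal Y\longrightarrow\mathcal Y\times\overline{\mathcal H}\longrightarrow\overline Y\times\overline{\mathcal H}.$$
The first map is the graph of $h$, so it is finite. The second is separated and quasi-finite. By (Q4), $\mathcal Y$ is open in a stack finite over $\overline Y\times\overline{\mathcal H}$. That stack is proper over $T$ with finite diagonal. ∎

## 6. Preparing the boundary

An **elementary étale neighbourhood** of a point $s$ of an algebraic space $S$ is an étale morphism from a pointed scheme $(T,s')\to(S,s)$ with trivial residue field extension. Every point of a noetherian algebraic space has one [RG, 5.7.6].

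**Proposition 6.1.** *Let $S$ be a noetherian algebraic space and $U\subset S$ the complement of an effective Cartier divisor. Let $\mathcal X\to U$ be proper and quasi-finite with finite diagonal. After a finite sequence of $U$-admissible blow-ups of $S$, every point of $S$ has an affine elementary étale neighbourhood $T$ such that $\mathcal X_T=\mathcal X\times_ST$ has a finite chart.*

*Proof.* Call an algebraic space $Y$ over $S$ *good* if it has an étale covering by affine schemes $Y_\alpha$ such that each $\mathcal X_{Y_\alpha}$ has a finite chart. Goodness is étale local. By Lemma 2.1(a), any algebraic space over a good one is good.

Choose an étale surjection $S'\to S$ with $S'$ affine, such that the boundary divisor is defined on $S'$ by a single non-zero-divisor $t$. Put $U'=\{t\ne0\}$. Let $(S_i)$ be the cofiltered system of proper $S'$-schemes that are isomorphisms over $U'$ and in which $U'$ is schematically dense. Its limit is the relative Riemann–Zariski space $\mathrm{RZ}_{U'}(S')$.

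Let $(x_i)$ be a point of this limit, and put $\mathcal O=\varinjlim\mathcal O_{S_i,x_i}$. By [T, Prop. 2.2.1], there are a local ring $(A,\mathfrak m)$ of $U'$ and a valuation ring $R$ of $K=A/\mathfrak m$ such that $\mathcal O$ is the preimage of $R$ in $A$, and $R[1/t]=K$. (The last equality is the closed immersion condition in Temkin's definition of $\mathrm{Val}_{U'}(S')$.)

*Claim: if $\mathcal O^h$ is the henselization of $\mathcal O$, then $A'=\mathcal O^h[1/t]$ is a henselian local ring.*

Multiplication by $t$ is bijective on $\mathfrak m$. By flatness it is bijective on $\mathfrak n=\mathfrak m\mathcal O^h=\mathfrak m\otimes_{\mathcal O}\mathcal O^h$. So $\mathfrak n$ is an ideal of both $\mathcal O^h$ and $A'$.

The ring $\mathcal O^h/\mathfrak n=R^h$ is a domain, being the henselization of a normal local domain. Hence $A'/\mathfrak n=R^h\otimes_RK$ is a domain algebraic over $K$, that is, a field.

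The pair $(\mathcal O^h,\mathfrak n)$ is henselian. By Gabber's criterion [SP, Tag 09XI], this property depends only on the non-unital ring $\mathfrak n$. So $(A',\mathfrak n)$ is a henselian pair with $\mathfrak n$ maximal. This proves the claim.

Now $\mathcal X_{\mathcal O^h}=\mathcal X_{A'}$ is proper and quasi-finite over $A'$. It has a finite chart by Lemma 2.1(b). Since $\mathcal O^h=\varinjlim\mathcal O^h_{S_i,x_i}$, Lemma 2.1(c) shows that some $x_i$ has a good open neighbourhood in $S_i$.

Let $F_i\subset S_i$ be the complement of the largest good open subscheme. The $F_i$ form an inverse system, and we have just shown that its limit is empty. A cofiltered limit of non-empty spectral spaces along spectral maps is non-empty. So some $F_i$ is empty, that is, some $S_i$ is good.

By (Q5), some $U'$-admissible blow-up of $S'$ is good. By Corollary 3.2, there is a finite sequence of $U$-admissible blow-ups $\widetilde S\to S$ such that $\widetilde S\times_SS'$ is good. Then $\widetilde S$ is good, and we replace $S$ by it.

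Finally, let $(T_0,s')$ be an elementary étale neighbourhood of a point of $S$, and let $B=\mathcal O^h_{T_0,s'}$. Then $\operatorname{Spec}B$ is good. Every étale covering of $\operatorname{Spec}B$ is refined by a finite étale cover, so $\mathcal X_B$ has a finite chart by Lemma 2.1(a). Lemma 2.1(c) now gives the required $T$. ∎

## 7. The absolute case

**Theorem 7.1.** *Every algebraic stack $\mathcal X$ of finite type over $\mathbb Z$ with finite diagonal has a compactification over $\mathbb Z$.*

*Proof.* Let $U$ be the coarse space of $\mathcal X$. Choose a proper algebraic space $S$ containing $U$ as an open subspace (Q1). After blowing up $S\setminus U$, we may assume that $U$ is the complement of an effective Cartier divisor. This persists under further $U$-admissible blow-ups, so we may also assume the conclusion of Proposition 6.1.

Let $V$ be open with $U\subset V\subset S$. A *model over $V$* is a compactification $\mathcal Y\to V$ of $\mathcal X\to V$. By (D), it satisfies $\mathcal Y_U=\mathcal X$.

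The stack $\mathcal X$ is a model over $U$. Since $S$ is noetherian, there is a maximal $V$ over which a model $\mathcal Y$ exists. It suffices to prove that $V=S$.

Suppose not. Let $\xi$ be the generic point of a component of $C=(S\setminus V)_{\rm red}$. Choose an affine elementary étale neighbourhood $T$ of $\xi$ such that $\mathcal X_T$ has a finite chart. The map $T\times_SC\to C$ induces an isomorphism on local rings at the chosen generic point. After shrinking $T$ to a smaller affine neighbourhood, this map is an open immersion.

Let $V^+$ be the union of $V$ and the image of $T$. Then $V^+\ne V$, and $T\to V^+$ is an étale neighbourhood of $V^+\setminus V$. Put
$$V'=V\times_ST\subset T,\qquad \mathcal Y'=\mathcal Y\times_VV'.$$
We now modify the model $\mathcal Y$ twice.

*First modification.* The open immersion $\mathcal X_T\to\mathcal Y'$ is affine, being a base change of $U\to S$. It is also schematically dense. Let $M$ be the sheaf on $\mathcal Y'$ given by Proposition 4.1, and apply Lemma 3.1 to $M$ and $\mathcal Y'\to\mathcal Y$. After $\mathcal X$-admissible blow-ups of $\mathcal Y$, the stack $\mathcal Y'$ has a faithful vector bundle. The new $\mathcal Y$ is still a model over $V$.

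*Second modification.* The coarse space $Y$ of $\mathcal Y$ is proper over $V$ and equals $U$ over $U$. By (Q5), some $U$-admissible blow-up $\widetilde V\to V$ factors through $Y$. Replace $\mathcal Y$ by the schematic closure of $\mathcal X$ in $\mathcal Y\times_Y\widetilde V$.

This is again a model over $V$. It is representable over the previous model, so $\mathcal Y'$ still has a faithful vector bundle. Moreover, $\mathcal Y'$ is now proper and quasi-finite over $\widetilde V\times_VV'$. The latter is a blow-up of $V'$, hence a quasi-projective $T$-scheme.

*Extension.* By Proposition 5.2, $\mathcal Y'\to T$ has a compactification $\overline{\mathcal Y'}\to T$. Since $\mathcal Y'\to V'$ is proper, (D) gives
$$\overline{\mathcal Y'}\times_TV'=\mathcal Y'=\mathcal Y\times_VV'.$$
By (Q6), $\mathcal Y$ and $\overline{\mathcal Y'}$ glue to a stack $\mathcal Y^+\to V^+$. Properness, finiteness of the diagonal, and schematic density of $\mathcal X$ can all be checked on the étale cover $V\sqcup T\to V^+$. So $\mathcal Y^+$ is a model over $V^+$. This contradicts the maximality of $V$. ∎

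## 8. Proof of Theorem 1.1

An affine morphism followed by a proper one is separated. Conversely, let $f:\mathcal X\to\mathcal S$ be a separated morphism of qf-stacks, so that $f$ has finite diagonal. In Steps 1–3 we assume that both stacks are of finite type over $\mathbb Z$.

**Step 1: $f$ has a compactification if $\mathcal S$ has finite diagonal.** In this case $\mathcal X$ has finite diagonal, so Theorem 7.1 gives a compactification $\overline{\mathcal X}$ over $\mathbb Z$. The composite
$$\mathcal X\to\mathcal X\times\mathcal S\to\overline{\mathcal X}\times\mathcal S$$
is a finite morphism followed by an open immersion. By (Q4), $\mathcal X$ is open in a stack finite over $\overline{\mathcal X}\times\mathcal S$. That stack is proper with finite diagonal over $\mathcal S$.

**Step 2: $f$ has a compactification.** We use induction along the filtration in (Q7). We may thus assume given:

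* an open $\mathcal V\subset\mathcal S$ and a compactification $\mathcal Y\to\mathcal V$ of $\mathcal X_{\mathcal V}\to\mathcal V$;
* an étale neighbourhood $\mathcal T\to\mathcal S$ of $\mathcal S\setminus\mathcal V$, with $\mathcal T$ of finite type over $\mathbb Z$ and with finite diagonal.

Put $\mathcal V'=\mathcal V\times_{\mathcal S}\mathcal T$. Glue $\mathcal Y_{\mathcal V'}$ and $\mathcal X_{\mathcal T}$ along their common open substack $\mathcal X_{\mathcal V'}$. This gives a stack $\mathcal Q$ of finite type over $\mathcal T$, with $\mathcal Q_{\mathcal V'}=\mathcal Y_{\mathcal V'}$.

We check that $\mathcal Q\to\mathcal T$ has finite diagonal. Over the product of either open piece with itself, this is clear. Over a mixed product, the diagonal restricts to the graph
$$\mathcal X_{\mathcal V'}\longrightarrow\mathcal X_{\mathcal T}\times_{\mathcal T}\mathcal Y_{\mathcal V'}=\mathcal X_{\mathcal V'}\times_{\mathcal V'}\mathcal Y_{\mathcal V'} .$$
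This is finite because $\mathcal Y\to\mathcal V$ has finite diagonal.

By Step 1, $\mathcal Q\to\mathcal T$ has a compactification $\overline{\mathcal Q}$. By (D), $\overline{\mathcal Q}_{\mathcal V'}=\mathcal Y_{\mathcal V'}$. By (Q6), $\mathcal Y$ and $\overline{\mathcal Q}$ glue to a stack $\mathcal Z$ that is proper with finite diagonal over $\mathcal S$. The open substacks $\mathcal X_{\mathcal V}$ and $\mathcal X_{\mathcal T}$ glue to a schematically dense open substack of $\mathcal Z$. By the uniqueness in (Q6), this open substack is $\mathcal X$.

**Step 3: refinements.** If $f$ is representable, replace $\mathcal Z$ by its relative coarse space over $\mathcal S$ [AOV, §3]. Smooth-locally on $\mathcal S$ this is the ordinary coarse space. By (Q2) it is proper and representable over $\mathcal S$, and it contains $\mathcal X$ as an open substack.

In all cases, blow up $\mathcal Z\setminus\mathcal X$. Then $\mathcal X$ is the complement of a Cartier divisor, so the open immersion $\mathcal X\to\mathcal Z$ is affine.

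**Step 4: the general case.** By (Q8), factor $f$ as $\mathcal X\to\mathcal X_1\to\mathcal S$. The first map is affine, and is a closed immersion if $f$ is of finite type. The second is finitely presented with finite diagonal, and is representable if $f$ is.

Write $\mathcal S=\varprojlim\mathcal S_\lambda$ as in (Q8). For large $\lambda$, the morphism $\mathcal X_1\to\mathcal S$ is the base change of a morphism $\mathcal X_\lambda\to\mathcal S_\lambda$ with the same properties.

Apply Steps 2 and 3 to $\mathcal X_\lambda\to\mathcal S_\lambda$ and pull back to $\mathcal S$. This gives an affine open immersion $\mathcal X_1\to\mathcal Z_1$, where $\mathcal Z_1\to\mathcal S$ is proper with finite diagonal, and representable if $f$ is. The composite $\mathcal X\to\mathcal Z_1$ is affine, which proves (a).

If $f$ is of finite type, then $\mathcal X\to\mathcal Z_1$ is an affine immersion. Taking $\mathcal Z$ to be its schematic image proves (b). ∎

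**Example 8.1 (the stabilizers must be affine).** Let $E$ be an elliptic curve over $K=\mathbb C((t))$ with non-integral $j$-invariant. The morphism $BE\to\operatorname{Spec}\mathbb C[[t]]$ is separated and of finite type. Suppose it factors through an affine morphism $BE\to\mathcal Z$, with $\mathcal Z$ proper over $\mathbb C[[t]]$.

By the valuative criterion, the image of the base point of $BE$ extends to a point $z\in\mathcal Z(R')$, for some discrete valuation ring $R'$ dominating $\mathbb C[[t]]$. Let $K'$ be its fraction field. The group space $\operatorname{Aut}(z)$ is proper over $R'$, and its generic fibre contains $E_{K'}$ as a closed subgroup.

The closure of $E_{K'}$ is a proper flat group space over $R'$. It is smooth because the residue characteristic is 0. So $E_{K'}$ has good reduction, contradicting the choice of $j$.
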